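\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,esint,geometry,hyperref}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{propositionA}[theoremA]{Proposition}
\newtheorem{lemmaA}[theoremA]{Lemma}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\title[Optimal size of singular sets]{Optimal size of the singular set for variational integrals with H\"older densities}
\author{Claude}
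\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study vector-valued minimizers of convex integrals $\int F(x,u,Du)\,dx$ in $\R^n$ when $F$ is only H\"older continuous, or only continuous, in $(x,u)$. Under a standard uniform continuity condition on $D_z^2F$, we prove that the singular set has Hausdorff dimension less than $n-2$, up to the boundary and for every modulus of continuity. Earlier bounds tend to $n$ as the H\"older exponent tends to zero. We also construct minimizers whose singular sets have dimension arbitrarily close to $n-2$, so the bound is optimal.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the singular set of minimizers of
\[
\F(w,\Omega)\coloneqq\int_\Omega F(x,w,Dw)\,dx,\qquad w\colon\Omega\subset\R^n\to\R^N,\quad n\ge2,
\]
when the dependence of $F$ on its first two arguments is too rough for an Euler--Lagrange equation to exist. The model is $F(x,y,z)=h(x,y)G(z)$ with a H\"older density $h$.

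Our starting point is the isoperimetric problem with a perimeter density $h$ and a volume density $f$. Near a regular point its solutions are graphs of volume-constrained minimizers of such an integral, with $N=1$ and $G(z)=\sqrt{1+|z|^2}$. Beck, Cinti and Seis proved the following.

\begin{theoremA}[\cite{BCS}]\label{thmA}
Let $h\in C^{0,\alpha}(\R^n)$ and $f\in C^{0,\gamma}(\R^n)$ be positive, with $\alpha,\gamma\in(0,1)$. Then isoperimetric sets have $C^{1,\alpha/(2-\alpha)}$ boundary outside a set of Hausdorff dimension at most $n-8$.
\end{theoremA}

The exponent $\alpha/(2-\alpha)$ comes from the general theory of non-differentiable functionals, where it also governs vector-valued minimizers on their regular set \cite{Sch}. The dimension $n-8$ comes from Tamanini's theory \cite{Tam}. It does not depend on $\alpha$: a rough density allows no larger singular set than a smooth one. Our aim is to prove this second half of Theorem \ref{thmA} in the general theory, where the known results suggest the opposite behavior.

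Let $\Omega$ be bounded and open, $p\ge2$, $L\ge1$ and $\jp z\coloneqq(1+|z|^2)^{1/2}$. Let $\omega\colon[0,\infty)\to[0,L]$ be concave and non-decreasing, with $\omega(0+)=0$. We assume that $F$ is of class $C^2$ in $z\in\R^{N\times n}$ and satisfies
\begin{gather}
L^{-1}\jp z^p\le F(x,y,z)\le L\jp z^p,\tag{H1}\label{H1}\\
D_z^2F(x,y,z)\zeta\cdot\zeta\ge L^{-1}\jp z^{p-2}|\zeta|^2,\qquad |D_z^2F(x,y,z)|\le L\jp z^{p-2},\tag{H2}\label{H2}\\
|F(x,y,z)-F(\tilde x,\tilde y,z)|\le\omega(|x-\tilde x|+|y-\tilde y|)\jp z^p.\tag{H3}\label{H3}
\end{gather}
We also assume that for every $t>0$ there is $\tau>0$ such that, for all $x,y,z,\tilde z$,
\begin{equation}
|z-\tilde z|\le\tau\jp z\quad\Longrightarrow\quad|D_z^2F(x,y,z)-D_z^2F(x,y,\tilde z)|\le t\jp z^{p-2}.\tag{H4}\label{H4}
\end{equation}
We speak of the \emph{H\"older case} if $\omega(t)\le Ct^\alpha$ for some $\alpha\in(0,1]$.

For $N>1$ minimizers can be singular even if $F$ is smooth \cite{GM,SY}. In the H\"older case they are of class $C^1$ outside a closed null set \cite{GG83}. For smooth integrands $F=F(z)$ one can differentiate the Euler--Lagrange system and find that the singular set has dimension less than $n-2$. The same bound holds when $F$ is quadratic in $z$ \cite{GG82}. For general integrands, the best estimate we know of is due to Kristensen and Mingione.

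\begin{theoremA}[\cite{KM06}]\label{thmB}
Assume \eqref{H1}--\eqref{H3} in the H\"older case, with $D_z^2F$ continuous. Then the singular set of a minimizer $u$ has dimension at most $n-\min\{\alpha,q-p\}$, where $q>p$ is the higher integrability exponent of $Du$.
\end{theoremA}

This builds on Mingione's estimates for elliptic systems, which give $n-2\alpha$ in the absence of dependence on $u$ \cite{Min03a,Min03b}. Almost minimizers are treated in \cite{KM05}, and \cite{Min06,Beck} are general accounts. For quasiconvex integrands, the dimension was recently shown to be less than $n$ \cite{DKMS}.

These estimates are too weak to exclude that every boundary point is singular, unless $\alpha$ is large. Almost everywhere boundary regularity is known for $\alpha>1/2$ under additional structural assumptions \cite{DKM,KM10}. If $\omega$ is an arbitrary modulus, then outside the low-dimensional range $n\le p+2$ of Campanato's theory we know of no dimension estimate. The basic result here, which also covers quasiconvex integrands, is the following.

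\begin{theoremA}[\cite{FM}]\label{thmC}
Under \eqref{H1}--\eqref{H4}, a minimizer is of class $C^{0,\beta}$ for every $\beta<1$ outside a closed set of Lebesgue measure zero.
\end{theoremA}

We call $u\in W^{1,p}(\Omega;\R^N)$ an \emph{$\omega$-minimizer} if
\[
\F(u,B_r)\le(1+\omega(r))\F(w,B_r)
\]
for all balls $B_r\subset\Omega$ of radius less than some $r_0>0$ and all $w\in u+W_0^{1,p}(B_r;\R^N)$. We also consider weak solutions of
\begin{equation}\label{system}
\Div a(x,u,Du)=0.
\end{equation}
Here it is always understood that $a$ is of class $C^1$ in $z$, that $|a|\le L\jp z^{p-1}$, that $D_za$ satisfies \eqref{H2} and \eqref{H4} in place of $D_z^2F$, and that $a$ satisfies \eqref{H3} with $\jp z^{p-1}$ in place of $\jp z^p$. Our main result is the following.

\begin{theorem}\label{main}
Assume \eqref{H1}--\eqref{H4}. Let $u\in W^{1,p}(\Omega;\R^N)$ be an $\omega$-minimizer of $\F$ or a weak solution of \eqref{system}. Then there is a relatively closed set $\Sigma\subset\Omega$, empty if $n=2$, with
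\[
\dim_{\mathcal H}\Sigma\le n-2-\delta,\qquad\delta=\delta(n,N,p,L)>0,
\]
if $n\ge3$, such that $u\in C^{0,\beta}_{\rm loc}(\Omega\setminus\Sigma)$ for every $\beta<1$. In the H\"older case, $u\in C^{1,\beta}_{\rm loc}(\Omega\setminus\Sigma)$ for some $\beta>0$.
\end{theorem}

The number $\delta$ is independent of $\omega$, and in particular of $\alpha$. The estimate extends to the boundary.

\begin{theorem}\label{boundary}
Let $\partial\Omega$ be of class $C^1$ and $g\in C^1(\overline\Omega;\R^N)$. Let $u\in g+W_0^{1,p}(\Omega;\R^N)$ minimize $\F$ in this class, or solve \eqref{system}. Then Theorem \ref{main} holds with $\overline\Omega$ in place of $\Omega$, with $\delta$ depending also on $\|Dg\|_\infty$. For the last assertion we require $\partial\Omega$ and $g$ to be of class $C^{1,\alpha}$. In particular, for every $\alpha>0$, $\mathcal H^{n-1}$-almost every boundary point is regular.
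\end{theorem}

The number $n-2$ cannot be lowered.

\begin{theorem}\label{sharp}
Let $n\ge3$, $\alpha\in(0,1)$ and $d<n-2$. There are $N$, a domain $\Omega\subset\R^n$, a bounded and uniformly positive definite symmetric tensor $A\in C^{0,\alpha}(\R^N)$, and a bounded map $u\in W^{1,2}(\Omega;\R^N)$ that minimizes
\[
\int_\Omega\big(1+A(w)Dw\cdot Dw\big)\,dx
\]
for its boundary values and is discontinuous on a set of dimension greater than $d$. The map $u$ also solves $\Div(A(u)Du)=0$.
\end{theorem}

Thus for $p=2$ and every $\alpha\in(0,1)$, the supremum of the possible dimensions, over all $N$ and $L$, is exactly $n-2$, and it is not attained. The earlier singular minimizers known to us have singular sets of dimension at most $n-3$. Theorem \ref{sharp} also shows that the bound $n-3$, proved in \cite{GG84} for bounded minimizers of quadratic functionals with splitting coefficients, fails for general quadratic functionals.

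Finally, we can allow a volume constraint as in Theorem \ref{thmA}. There $g(x,y)=\int_0^yf(x,t)\,dt$.

\begin{corollary}\label{constraint}
Assume \eqref{H1}--\eqref{H4} in the H\"older case. Let $g(x,y)$ be integrable in $x$ and $L$-Lipschitz in $y$, with $g(x,y+te_1)-g(x,y)\ge t/L$ for $t>0$. Suppose that $u$ minimizes $\F$ among the maps $w$ with the same boundary values and the same value of $\int_\Omega g(x,w)\,dx$. Then the conclusions of Theorem \ref{main} hold.
\end{corollary}

Two limitations should be noted. Hypothesis \eqref{H4} is the one used in Theorem \ref{thmC}, but Theorem \ref{thmB} does not need it. We can drop it for Lipschitz minimizers (Remark \ref{lip}), and we do not know whether it can be dropped in general. Also, our example uses $p=2$ and the dependence on $u$, so it does not decide the optimal dimension for integrands $F=F(z)$.

We now describe the proof. As in \cite{GG83,BCS}, we compare $u$ on each ball with the solution of a frozen problem. The proof of Theorem \ref{thmB} sums the comparison errors over all balls and obtains a fractional derivative of $Du$, whose order is limited by $\alpha$. We sum only over balls centered at singular points. Following Foss and Mingione \cite{FM}, we measure the oscillation of $Du$ relative to the size of $Du$. Outside a set of dimension less than $n-p$, this ratio stays bounded below at a singular point on \emph{all} small scales, while the relative comparison error tends to zero. The error can therefore be absorbed, however slowly it decays. This gives a recursive count of singular balls in which only the frozen problem appears. It plays the role of Federer's dimension reduction \cite{Fed}, without blow-up limits or a monotonicity formula. Coverings of the singular set by a different method, porosity, were used for Lipschitz minimizers in \cite{KM07}.

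\begin{example}
Let $F(x,y,z)=h(x,y)G(z)$, where $h$ is uniformly continuous and lies between two positive constants. Let $G$ satisfy \eqref{H1}, \eqref{H2} and $|D^3G(z)|\le C\jp z^{p-3}$. Then \eqref{H1}--\eqref{H4} hold. For $n=3$ and $h\in C^{0,\alpha}$, the bound in Theorem \ref{thmB} is at least $3-\alpha$, whereas Theorem \ref{main} gives a dimension less than $1$.
\end{example}

The rest of the paper is divided as follows:
\begin{itemize}
\item Section \ref{s2} fixes the notation and recalls some standard facts;
\item Section \ref{s3} introduces the comparison problem and estimates the error;
\item Section \ref{s4} contains the decay estimates for the comparison problem;
\item in Section \ref{s5} we prove Theorems \ref{main} and \ref{boundary} and Corollary \ref{constraint};
\item in Section \ref{s6} we construct the example of Theorem \ref{sharp}.
\end{itemize}

\section{Notation and preliminaries}\label{s2}

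Until Section \ref{s6}, $a\lesssim b$ means $a\le Cb$ with $C=C(n,N,p,L)$, unless stated otherwise. We write $a\approx b$ if $a\lesssim b\lesssim a$. The mean value of $w$ on a set $D$ is $(w)_D$.

The map $V(z)\coloneqq\jp z^{(p-2)/2}z$ is a diffeomorphism of $\R^{N\times n}$ with Lipschitz inverse. It satisfies
\begin{gather}
|V(z)-V(\tilde z)|^2\approx(\jp z+\jp{\tilde z})^{p-2}|z-\tilde z|^2,\qquad1+|V(z)|^2\approx\jp z^p,\label{V}\\
DV(z)=\jp z^{\frac{p-2}2}\,T\Big(\frac z{\jp z}\Big),\qquad T(b)\coloneqq I+\frac{p-2}2\,b\otimes b.\label{DV}
\end{gather}

We treat interior and boundary points together. Let $U$ be either $\R^n$ or $\{x_n>0\}$, and put $U_r(x)\coloneqq U\cap B_r(x)$ for $x\in\overline U$. These sets are convex and contain a ball of radius $r/2$, so the Poincar\'e and Sobolev inequalities hold on them with uniform constants. In the \emph{local setting}, $u\in W^{1,p}(U_{R_0}(0);\R^N)$ vanishes on $\partial U\cap B_{R_0}(0)$, and it either solves \eqref{system} or satisfies
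\begin{equation}\label{omin}
\F(u,U_r(x))\le(1+\omega(r))\F(w,U_r(x))\qquad\text{for all }w\in u+W^{1,p}_0(U_r(x);\R^N)
\end{equation}
whenever $B_r(x)\subset B_{R_0}(0)$. From now on $x\in\overline U\cap B_{R_0/2}(0)$ and $0<r\le R_0/2\le1$.

Theorem \ref{main} is a statement about the local setting with $U=\R^n$. For Theorem \ref{boundary}, flatten the boundary near a given point by a $C^1$ diffeomorphism $\Psi$ whose differential is close to an isometry. Replace $u$ by $(u-g)\circ\Psi$, and $F$ by
\[
F\big(\Psi,\;y+g\circ\Psi,\;z(D\Psi)^{-1}+Dg\circ\Psi\big)\,|\det D\Psi|.
\]
Convexity and \eqref{H1} give $|D_zF|\lesssim\jp z^{p-1}$. Hence the new integrand satisfies \eqref{H1}--\eqref{H4}, with a new modulus and with a constant depending only on $n,N,p,L$ and $\|Dg\|_\infty$. The H\"older case is preserved if $\partial\Omega$ and $g$ are of class $C^{1,\alpha}$. The system \eqref{system} is transformed in the same way.

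For a map $w$ we define the \emph{excess} and the \emph{energy}
\[
\Phi_w(x,r)\coloneqq\fint_{U_r(x)}\big|V(Dw)-(V(Dw))_{U_r(x)}\big|^2,\qquad
H_w(x,r)\coloneqq1+\fint_{U_r(x)}|V(Dw)|^2.
\]
Both $\Phi_w^{1/2}$ and $H_w^{1/2}$ are $1$-Lipschitz functions of $V(Dw)$ in the normalized $L^2$ norm. Comparing $V(Dw)$ with its mean on $U_r(x)$ shows that, if $U_{\theta r}(y)\subset U_r(x)$,
\begin{equation}\label{sub}
\Phi_w(y,\theta r)\lesssim\theta^{-n}\Phi_w(x,r),\qquad
\big|H_w(y,\theta r)^{1/2}-H_w(x,r)^{1/2}\big|\lesssim\theta^{-n/2}\Phi_w(x,r)^{1/2}.
\end{equation}
For $w=u$ we drop the subscript, and we set
\[
e(x,r)\coloneqq\frac{\Phi(x,r)}{H(x,r)},\qquad\mu(x,r)\coloneqq r^pH(x,r).
\]

For $Z\in\R^{N\times n}$, let $Z'$ denote its first $n-1$ columns. If $y\in\partial U$ and $w=0$ on $\partial U\cap B_r(y)$, then
\begin{equation}\label{trace}
|Z'|\lesssim\fint_{U_r(y)}|Dw-Z|.
\end{equation}
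This follows from the trace and Poincar\'e inequalities applied to $w(x)-Zx$, whose trace is affine with gradient $-Z'$.

We use two further standard facts. The first is higher integrability, which follows from the Caccioppoli inequality and Gehring's lemma, in the interior and up to the boundary.

\begin{propositionA}[{\cite[Chapter 6]{Giusti}; see also \cite{KM05,KM06,KM10}}]\label{higher}
There is $q=q(n,N,p,L)>p$ such that, in the local setting,
\[
\Big(\fint_{U_{r/2}(x)}\jp{Du}^q\Big)^{p/q}\lesssim H(x,r).
\]
The same bound holds for $Dv$ if $v$ minimizes $\int F_0(Dv)$ in $u+W_0^{1,p}(U_{r/2}(x);\R^N)$ and $F_0$ satisfies \eqref{H1}.
\end{propositionA}

\begin{lemmaA}[{\cite[Chapter 2]{Giusti}}]\label{density}
If $k\in L^1_{\rm loc}(\R^n)$ and $0<t<n$, the set of points $x$ with $\limsup_{r\to0}r^{-t}\int_{B_r(x)}|k|>0$ is $\mathcal H^t$-negligible. For $t\le0$ it is empty.
\end{lemmaA}

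\section{The comparison problem}\label{s3}

A \emph{frozen solution} in $U_r(x)$ is a map $v\in W^{1,p}(U_r(x);\R^N)$ that vanishes on $\partial U\cap B_r(x)$ and solves
\[
\Div a_0(Dv)=0,
\]
where $a_0=D_zF(x_0,y_0,\cdot)$ or $a_0=a(x_0,y_0,\cdot)$ for some $(x_0,y_0)$. We will use only that $Da_0$ satisfies \eqref{H2} and \eqref{H4}, uniformly in $(x_0,y_0)$. This class is invariant under the rescaling $v\mapsto v(r\,\cdot)/r$.

\begin{lemma}[Error estimate]\label{comparison}
For every $(x,r)$ there is a frozen solution $v$ in $U_{r/2}(x)$ with
\[
\fint_{U_{r/2}(x)}|V(Du)-V(Dv)|^2\le\kappa(\mu(x,r))\,H(x,r),\qquad\text{where }\kappa(t)\coloneqq C\omega(t^{1/p})^{1-p/q}
\]
and $C=C(n,N,p,L)$.
\end{lemma}

\begin{proof}
All integrals are over $D\coloneqq U_{r/2}(x)$. Let $y_0\coloneqq(u)_D$, $H\coloneqq H(x,r)$ and $\mu\coloneqq\mu(x,r)$.

Suppose first that \eqref{omin} holds. Let $F_0\coloneqq F(x,y_0,\cdot)$, and let $v$ minimize $\int F_0(Dv)$ in $u+W_0^{1,p}(D;\R^N)$. Then $v$ is a frozen solution, and $\fint\jp{Dv}^p\lesssim H$ by minimality. We use \eqref{H2} and the equation for $v$, and then \eqref{H3} and \eqref{omin}, to get
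\begin{align*}
\fint|V(Du)-V(Dv)|^2&\lesssim\fint\big(F_0(Du)-F_0(Dv)\big)\\
&\lesssim\omega(r)H+\fint\omega(r+|u-y_0|)\jp{Du}^p+\fint\omega(r+|v-y_0|)\jp{Dv}^p.
\end{align*}
Let $w$ be $u$ or $v$. By Poincar\'e's inequality, $r+\fint|w-y_0|\lesssim rH^{1/p}=\mu^{1/p}$. Since $\omega$ is bounded and concave, H\"older's inequality, Proposition \ref{higher} and Jensen's inequality give
\begin{equation}\label{holder}
\fint\omega(r+|w-y_0|)\jp{Dw}^p\lesssim\Big(\fint\omega(r+|w-y_0|)\Big)^{1-p/q}H\lesssim\omega(\mu^{1/p})^{1-p/q}H.
\end{equation}
As $r\le\mu^{1/p}$, the term $\omega(r)H$ obeys the same bound.

If $u$ solves \eqref{system}, let $a_0\coloneqq a(x,y_0,\cdot)$. By monotonicity there is a solution $v\in u+W_0^{1,p}(D;\R^N)$ of $\Div a_0(Dv)=0$. Testing both systems with $u-v$, we find
\[
\fint|V(Du)-V(Dv)|^2\lesssim\fint\omega(r+|u-y_0|)\jp{Du}^{p-1}|Du-Dv|.
\]
By \eqref{V}, $\jp{Du}^{(p-2)/2}|Du-Dv|\lesssim|V(Du)-V(Dv)|$. Young's inequality and \eqref{holder} with $w=u$ finish the proof.
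\end{proof}

\section{Decay estimates for the comparison problem}\label{s4}

We need two estimates for frozen solutions. The first will show that the excess decays on most small balls. It is classical, but we include the proof because the form of its right-hand side matters.

\begin{lemma}[Second derivatives]\label{second}
There is $s=s(n,N,p,L)>2$ such that every frozen solution $v$ in $U_r(x)$ satisfies, with $\xi\coloneqq V(Dv)$,
\[
\fint_{U_{r/8}(x)}|D\xi|^2+\Big(\fint_{U_{r/16}(x)}|D\xi|^s\Big)^{2/s}\lesssim r^{-2}\Phi_v(x,r).
\]
Hypothesis \eqref{H4} is not needed.
\end{lemma}

\begin{proof}
Let $B_\rho(y)\subset B_r(x)$, and let $\eta\in C_c^\infty(B_\rho(y))$ equal $1$ on $B_{\rho/2}(y)$, with $|D\eta|\lesssim1/\rho$. Testing with difference quotients in the direction $e_i$ gives
\begin{equation}\label{dq}
\int_U\eta^2\jp{Dv}^{p-2}|D\partial_iv|^2\lesssim\int_U|D\eta|^2\jp{Dv}^{p-2}|\partial_iv-Ze_i|^2.
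\end{equation}
This holds for all $i$ and all matrices $Z$ if $B_\rho(y)\subset U$. It holds for $i<n$ and $Z=0$ if $y\in\partial U$. By \eqref{DV}, $|D\xi|^2\approx\jp{Dv}^{p-2}|D^2v|^2$. We claim that in both cases
\begin{equation}\label{cacc}
\fint_{U_{\rho/2}(y)}|D\xi|^2\lesssim\rho^{-2}\Phi_v(y,\rho).
\end{equation}

Define $Z_0$ by $V(Z_0)=(\xi)_{U_\rho(y)}$. In the interior case, \eqref{cacc} follows from \eqref{dq} with $Z=Z_0$ and \eqref{V}. In the boundary case, the integrand on the right of \eqref{dq} is at most $|D\eta|^2|\xi'|^2$. By \eqref{trace} and \eqref{V},
\[
|V(Z_0)'|^2=\jp{Z_0}^{p-2}|Z_0'|^2\lesssim\fint_{U_\rho(y)}\jp{Z_0}^{p-2}|Dv-Z_0|^2\lesssim\Phi_v(y,\rho).
\]
Hence $\fint_{U_\rho(y)}|\xi'|^2\lesssim\Phi_v(y,\rho)$, which controls $D\partial_iv$ for $i<n$. By the interior case, the system holds almost everywhere in non-divergence form. Ellipticity then gives $|\partial_n^2v|\lesssim\sum_{i<n}|D\partial_iv|$, and \eqref{cacc} follows.

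Now let $y\in\overline U$ be arbitrary. If $\dist(y,\partial U)\ge\rho/4$, apply \eqref{cacc} on $B_{\rho/4}(y)$. Otherwise apply it on the ball of radius $3\rho/4$ around the projection of $y$ to $\partial U$. With \eqref{sub} we get
\[
\fint_{U_{\rho/8}(y)}|D\xi|^2\lesssim\rho^{-2}\Phi_v(y,\rho).
\]
The choice $(y,\rho)=(x,r)$ bounds the first term in the statement. For $B_\rho(y)\subset B_{r/8}(x)$, the Sobolev--Poincar\'e inequality turns the last estimate into
\[
\fint_{U_{\rho/8}(y)}|D\xi|^2\lesssim\Big(\fint_{U_\rho(y)}|D\xi|^{\frac{2n}{n+2}}\Big)^{\frac{n+2}n}.
\]
Gehring's lemma now bounds the second term.
\end{proof}

The second estimate says that the excess decays as soon as it is small compared with the energy, however large the energy may be. This is the only place where \eqref{H4} is used.

\begin{lemma}[Decay of the excess]\label{decay}
There is $C_*=C_*(n,N,p,L)$ with the following property. For every $\theta\in(0,1/400)$ there is $\eps>0$ such that every frozen solution $v$ in $U_r(x)$ with $\Phi_v(x,r)\le\eps H_v(x,r)$ satisfies
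\[
\Phi_v(x,\theta r)\le C_*\theta^2\Phi_v(x,r).
\]
\end{lemma}

\begin{proof}
After rescaling and translating, we may assume that $r=1$, $U=\{x_n>0\}$ and $x=te_n$ with $t\in[0,1]$. Interior balls correspond to $t=1$. Suppose that the claim fails for some $\theta$. Then there are counterexamples $v_k$, with vector fields $a_k$ and centers $x_k=t_ke_n$, such that $\Phi_k\coloneqq\Phi_{v_k}(x_k,1)>0$ and $\Phi_k/H_{v_k}(x_k,1)\to0$.

Let $\xi_k\coloneqq V(Dv_k)$, and define $Z_k$ by $V(Z_k)=(\xi_k)_{U_1(x_k)}$. Since $H_{v_k}(x_k,1)=1+|V(Z_k)|^2+\Phi_k$, we obtain from \eqref{V} that
\begin{equation}\label{close}
\fint_{U_1(x_k)}\frac{|Dv_k-Z_k|^2}{\jp{Z_k}^2}\lesssim\frac{\Phi_k}{\jp{Z_k}^p}\to0.
\end{equation}
Along a subsequence,
\[
t_k\to t,\qquad Z_k/\jp{Z_k}\to b,\qquad\jp{Z_k}^{2-p}Da_k(Z_k)\to\mathbb A,
\]
where $\mathbb A$ is bounded and elliptic with constant $L$. On $D\coloneqq U_{1/16}(te_n)$, \eqref{close} and \eqref{H4} imply
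\begin{equation}\label{coeff}
\jp{Dv_k}^{2-p}Da_k(Dv_k)\to\mathbb A,\qquad T(Dv_k/\jp{Dv_k})\to T(b),
\end{equation}
boundedly and in measure. Define
\[
W_k\coloneqq\Phi_k^{-1/2}\big(\xi_k-V(Z_k)\big),\qquad Y_k\coloneqq\Phi_k^{-1/2}\jp{Dv_k}^{\frac{p-2}2}D^2v_k.
\]
By Lemma \ref{second}, we may assume that $W_k\to W$ weakly in $W^{1,2}(D)$ and strongly in $L^2(D)$, and that $Y_k\to Y$ weakly in $L^2(D)$. Moreover $\|W\|_{W^{1,2}(D)}\lesssim1$.

Write $Y_i$ for the matrix $(Y^\sigma_{ij})_{\sigma,j}$. Using \eqref{coeff}, we pass to the limit in the chain rule \eqref{DV} and in the non-divergence form of the system. This gives
\[
\partial_iW=T(b)Y_i,\qquad Y^\sigma_{ij}=Y^\sigma_{ji},\qquad\sum_i(\mathbb AY_i)e_i=0.
\]
Hence $T(b)^{-1}W$ is curl-free on the convex set $D$. It equals $Dw$ for some $w$ with $\Div(\mathbb ADw)=0$.

Suppose that $t<1/100$. Then \eqref{trace} and \eqref{close} give $b'=0$, and so $(Dw)'=W'$. The trace of $\xi_k'$ on $\partial U$ vanishes. Thus $W_k'$, and therefore $W'$, has constant trace on the flat part of $\partial D$. This means that $w$ is affine there, and its tangential gradient is bounded by the trace inequality.

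We apply the boundary estimates for systems with constant coefficients if $t<1/100$, and the interior estimates otherwise. In both cases $|DW|\lesssim1$ in $U_{1/200}(te_n)$. By strong convergence,
\[
\lim_{k\to\infty}\frac{\Phi_{v_k}(x_k,\theta)}{\Phi_k}=\fint_{U_\theta(te_n)}|W-(W)_{U_\theta(te_n)}|^2\le C\theta^2
\]
with $C=C(n,N,p,L)$. This is a contradiction if $C_*>C$.
\end{proof}

\section{Proof of the regularity result}\label{Section_regularity}\label{s5}

We first transfer Lemma \ref{decay} to $u$. The resulting criterion is of the type introduced in \cite{FM}.

\begin{proposition}[Regularity criterion]\label{criterion}
There are $\eps_1,\eps_2>0$ with the following property. If $e(x_0,r)<\eps_1$ and $\mu(x_0,r)<\eps_2$ for some $r$, then $u$ is of class $C^{0,\beta}$ for every $\beta<1$ in a neighborhood of $x_0$ in $\overline U$. In the H\"older case it is of class $C^{1,\beta}$ there, for some $\beta>0$.
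\end{proposition}

\begin{proof}
Suppose that $e\coloneqq e(x,r)\le\eps_1$ and $\mu\coloneqq\mu(x,r)\le\eps_2$. Write $H\coloneqq H(x,r)$ and $\kappa\coloneqq\kappa(\mu)$, and let $v$ be given by Lemma \ref{comparison}. By \eqref{sub},
\[
\Phi_v(x,r/2)\lesssim(e+\kappa)H,
\]
and $H_v(x,r/2)\ge H/2$ if $e+\kappa$ is small. If $e+\kappa$ is small in terms of $\theta<1/800$, we can thus apply Lemma \ref{decay} with ratio $2\theta$. Comparing $u$ with $v$ once more, we get
\[
\Phi(x,\theta r)\le C_1\theta^2eH+C_1\theta^{-n}\kappa H,\qquad C_1=C_1(n,N,p,L).
\]
Fix $\theta$ with $C_1\theta^2\le1/4$. By \eqref{sub},
\begin{equation}\label{Hgrowth}
\Big|\frac{H(x,\theta r)^{1/2}}{H^{1/2}}-1\Big|\lesssim\theta^{-n/2}e^{1/2}.
\end{equation}
Choose $\eps_1$ so small that the above applies when $e+\kappa\le2\eps_1$, and that $H/2\le H(x,\theta r)\le2H$. Then choose $\eps_2$ with $\kappa(\eps_2)\le\eps_1$ and $2C_1\theta^{-n}\kappa(\eps_2)\le\eps_1/2$. We obtain
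\begin{equation}\label{step}
e(x,\theta r)\le\tfrac12e+2C_1\theta^{-n}\kappa(\mu)\le\eps_1,\qquad\mu(x,\theta r)\le2\theta^p\mu\le\tfrac12\mu,
\end{equation}
so the step can be iterated.

By continuity, the hypothesis holds for all $x$ near $x_0$. For these $x$ we have $\mu(x,\theta^kr)\le2^{-k}\eps_2$, and \eqref{step} shows that $e(x,\theta^kr)\to0$ uniformly. By \eqref{Hgrowth}, $H(x,\rho)\le C_\sigma\rho^{-\sigma}$ for every $\sigma>0$, uniformly in $x$. Morrey's growth lemma gives the first assertion.

In the H\"older case $\kappa(2^{-k}\eps_2)$ decays geometrically, and so does $e(x,\theta^kr)$. Then \eqref{Hgrowth} shows that $H(x,\rho)$ is bounded. Hence $\Phi(x,\rho)\le C\rho^{2\beta}$ for some $\beta>0$. By Campanato's characterization, $V(Du)$ is of class $C^{0,\beta}$ near $x_0$, and so is $Du$.
\end{proof}

The next proposition is the main step. It uses neither \eqref{H4} nor any rate of decay of $\omega$.

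\begin{proposition}[Counting singular balls]\label{count}
The set
\[
\Sigma_1\coloneqq\Big\{x:\ \lim_{r\to0}\mu(x,r)=0\ \text{ and }\ \liminf_{r\to0}e(x,r)>0\Big\}
\]
has Hausdorff dimension at most $n-s$. It is empty if $s>n$.
\end{proposition}

\begin{proof}
Fix $\theta\in(0,1/64)$. Given $\eps\in(0,1)$, choose $\tau>0$ with $\kappa(\tau)\le\eps\theta^{n+2}$. For $R\le R_0/2$ let
\[
S\coloneqq\{x:\ e(x,r)\ge\eps\text{ and }\mu(x,r)\le\tau\text{ for all }r\le R\}.
\]
Countably many such sets cover $\Sigma_1$, so it suffices to estimate the dimension of $S$.

Let $x\in S$ and $r\le R$, and let $v$ be given by Lemma \ref{comparison}. Since $H(x,r)\le\Phi(x,r)/\eps$, the error is small compared with the excess itself:
\begin{equation}\label{absorb}
\fint_{U_{r/2}(x)}|V(Du)-V(Dv)|^2\le\theta^{n+2}\,\Phi(x,r).
\end{equation}
In particular $\Phi_v(x,r/2)\lesssim\Phi(x,r)$.

Choose a maximal set of points $x_j\in S\cap B_{r/64}(x)$ at mutual distance at least $\theta r/64$. The balls $B_{\theta r/64}(x_j)$ cover $S\cap B_{r/64}(x)$. The sets $D_j\coloneqq U_{\theta r}(x_j)$ lie in $U_{r/32}(x)$, and their overlap is bounded by a dimensional constant. By Poincar\'e's inequality and Lemma \ref{second},
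\[
\sum_j\Phi_v(x_j,\theta r)^{s/2}\lesssim(\theta r)^{s}\sum_j\fint_{D_j}|DV(Dv)|^s\lesssim\theta^{s-n}\Phi(x,r)^{s/2}.
\]
By \eqref{absorb} and since $s\ge2$,
\[
\sum_j\Big(\fint_{D_j}|V(Du)-V(Dv)|^2\Big)^{s/2}\le\Big(\sum_j\fint_{D_j}|V(Du)-V(Dv)|^2\Big)^{s/2}\lesssim\theta^s\Phi(x,r)^{s/2}.
\]
Adding the two estimates gives
\begin{equation}\label{recursion}
\sum_j\Phi(x_j,\theta r)^{s/2}\le C_2\,\theta^{s-n}\,\Phi(x,r)^{s/2},\qquad C_2=C_2(n,N,p,L)\ge1.
\end{equation}

The points $x_j$ belong to $S$ again, so we can iterate, starting from $r=R$. After $k$ steps, $S\cap B_{R/64}(x)$ is covered by $M_k$ balls of radius $\theta^kR/64$. Their centers $y$ lie in $S$ and satisfy
\[
\sum_y\Phi(y,\theta^kR)^{s/2}\le(C_2\theta^{s-n})^k\,\Phi(x,R)^{s/2}.
\]
Every term on the left is at least $\eps^{s/2}$, because $H\ge1$. Therefore
\[
M_k\le(\Phi(x,R)/\eps)^{s/2}\,(C_2\theta^{s-n})^k.
\]
It follows that $S$, and hence $\Sigma_1$, has dimension at most
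\[
n-s+\frac{\log C_2}{\log(1/\theta)},
\]
and is empty if this number is negative. We conclude by letting $\theta\to0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{boundary}]
By Section \ref{s2} it suffices to work in the local setting. Let $\Sigma$ be the set of points at which the hypothesis of Proposition \ref{criterion} fails for every $r$. It is relatively closed, and $u$ has the stated regularity outside it. Moreover $\Sigma\subset\Sigma_0\cup\Sigma_1$, where
\[
\Sigma_0\coloneqq\Big\{x:\ \limsup_{r\to0}\mu(x,r)>0\Big\}.
\]
By H\"older's inequality,
\[
\mu(x,r)^{q/p}\lesssim r^{q-n}\int_{U_r(x)}\jp{Du}^q.
\]
Proposition \ref{higher} and Lemma \ref{density} thus show that $\dim_{\mathcal H}\Sigma_0\le n-q$, and that $\Sigma_0$ is empty if $q\ge n$. Together with Proposition \ref{count}, this proves the theorems with $\delta\coloneqq\min\{s,q\}-2>0$.
\end{proof}

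\begin{remark}\label{lip}
Suppose that $u$ is locally Lipschitz and that $D_z^2F$ is jointly continuous. Then Theorem \ref{main} holds without \eqref{H4}. Indeed, Lemma \ref{decay} is then needed only for bounded $H_v$ and for $(x_0,y_0)$ in a compact set. In its proof the matrices $Z_k$ are bounded, and \eqref{coeff} follows from continuity.
\end{remark}

\begin{proof}[Proof of Corollary \ref{constraint}]
We show that $u$ is an $\omega$-minimizer for a H\"older modulus, by a volume adjustment in the spirit of \cite{CP}. Constants may now depend on $u$ and on all the data. Fix two distinct Lebesgue points of $\jp{Du}^p$ in $\Omega$. Every small ball $B_r\subset\Omega$ misses a fixed neighborhood of one of them, which we call $y$.

Let $w\in u+W_0^{1,p}(B_r;\R^N)$. We may assume that $w\ne u$ and $\F(w,B_r)\le\F(u,B_r)$. Set $M\coloneqq\fint_{B_r}\jp{Du}^p\ge1$, and define $\rho$ by
\[
\rho^{n+1+\alpha}=\int_{B_r}|u-w|\le Cr^{n+1}M^{1/p}\le Cr.
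\]
Replacing $u$ by $w$ changes the constraint by at most $L\rho^{n+1+\alpha}$. Fix a non-zero function $0\le\psi\in C_c^\infty(B_1)$. By the assumptions on $g$ and the intermediate value theorem, we can restore the constraint by adding $t\psi((\cdot-y)/\rho)e_1$ for some $|t|\le C\rho^{1+\alpha}$. This changes $\F$ by at most
\[
C\Big(\frac{|t|}\rho+|t|^\alpha\Big)\int_{B_\rho(y)}\jp{Du}^p\le C\rho^{n+\alpha}\le Cr^{n+\sigma}M,\qquad\sigma\coloneqq\frac\alpha{n+1+\alpha}.
\]
By minimality and \eqref{H1}, $\F(u,B_r)\le\F(w,B_r)+Cr^\sigma\F(u,B_r)$. For small $r$ we absorb the last term and apply Theorem \ref{main}.
\end{proof}

\section{Optimality of the bound}\label{s6}

We construct a self-similar map $u$ with two properties. First, a quadratic null Lagrangian is uniformly positive on $Du$. Second, the direction of $Du$ is a H\"older function of $u$. The use of null Lagrangians to build convex integrands is due to \v Sver\'ak and Yan \cite{SY}. Writing coefficients as functions of the solution goes back to Giusti and Miranda \cite{GM}. For large singular sets of linear systems with measurable coefficients, see \cite{Sou,JMS}. In this section constants may depend on the whole construction.

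\begin{proof}[Proof of Theorem \ref{sharp}]
In Steps 1--3 we take $n=3$.

\emph{Step 1: the building block.} Fix $\lambda\in(0,1/2)$ and radii $1<R<R'<(1-\lambda)/\lambda$. Let
\[
S_\pm(x)\coloneqq\lambda x\pm(1-\lambda)e_1,
\]
and let $K\subset[-1,1]e_1$ be the Cantor set with $K=S_+K\cup S_-K$. Its dimension is $\log2/\log(1/\lambda)$. For a word $I$ of length $|I|\ge0$ in the letters $\pm$, let $S_I$ be the corresponding composition. The balls $S_IB_{R'}$ with a given $|I|$ are disjoint. The compact set
\[
P\coloneqq\overline{B_R}\setminus(S_+B_R\cup S_-B_R)
\]
lies in the connected open set $O\coloneqq B_{R'}\setminus K$, and the sets $S_IP$ cover $B_R\setminus K$.

Choose $0\le\sigma\in C_c^\infty(O)$ with $\sigma>0$ on $P$. Put $\vartheta\coloneqq1/(2\lambda)>1$ and
\[
\varrho\coloneqq\vartheta\lambda^{-2}\big(\sigma\circ S_+^{-1}+\sigma\circ S_-^{-1}\big)-\sigma.
\]
Since $2\vartheta\lambda=1$, we have $\int\varrho=0$. As $O$ is connected, $\varrho=\Div Y$ for some $Y\in C_c^\infty(O;\R^3)$.

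Let $\eta\in C_c^\infty(O;[0,1])$ equal $1$ near $P\cup\spt Y$. Choose an integer $m\ge3$ with $(m-1)/(m+1)\ge\alpha$, and set
\[
\zeta\coloneqq\eta^m,\qquad X(x)\coloneqq\zeta(x)x,\qquad\phi\coloneqq(Y,X,\zeta)\in C_c^\infty(O;\R^7).
\]
With indices taken modulo $3$, the sum of $2\times2$ minors
\[
\mathcal N_0(D\phi)\coloneqq\sum_{j=1}^3\big(\partial_jY_j\,\partial_{j+1}X_{j+1}-\partial_{j+1}Y_j\,\partial_jX_{j+1}\big)
\]
is a null Lagrangian. Since $X(x)=x$ near $\spt Y$, we have $\mathcal N_0(D\phi)=\Div Y=\varrho$.

We claim that
\begin{equation}\label{encode}
|D\phi(x)-D\phi(y)|\le C|\phi(x)-\phi(y)|^\alpha\qquad\text{for all }x,y\in\R^3.
\end{equation}
Note that $|D\phi|\le C\eta^{m-1}$ and $|D^2\phi|\le C\eta^{m-2}$. Let $t\coloneqq|\phi(x)-\phi(y)|$, and assume $\eta(x)\ge\eta(y)$. If $\eta(x)^{m+1}\le t$, the left-hand side of \eqref{encode} is at most $Ct^{(m-1)/(m+1)}$. Otherwise $t<\zeta(x)$, so $\zeta(y)>0$ and $y\in B_{R'}$. Then
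\[
\zeta(x)|x-y|\le|X(x)-X(y)|+|y|\,|\zeta(x)-\zeta(y)|\le Ct,
\]
and in particular $|x-y|\le C\eta(x)$. Hence $\eta\le C\eta(x)$ on the segment from $x$ to $y$, and the left-hand side of \eqref{encode} is at most
\[
C\eta(x)^{m-2}|x-y|\le Ct\,\eta(x)^{-2}\le Ct^{(m-1)/(m+1)}.
\]
As $t$ is bounded, \eqref{encode} follows.

\emph{Step 2: the map.} Let $\phi_I\coloneqq\phi\circ S_I^{-1}$. On $\spt\phi_I$, the distance to $K$ is comparable to $\lambda^{|I|}$. So there is an integer $\ell_0\ge0$ with the following property: if $I\ne J$ and the supports of $\phi_I$ and $\phi_J$ meet, then $1\le\big||I|-|J|\big|\le\ell_0$. Put $\ell\coloneqq2\ell_0+1$ and $N\coloneqq7\ell$, and define
\[
u=(u^j)_{j\in\mathbb Z/\ell\mathbb Z},\qquad u^j\coloneqq\sum_{|I|\equiv j\ ({\rm mod}\ \ell)}\phi_I.
\]
The terms in each block $u^j$ have disjoint supports. Hence $u$ is bounded, and it is smooth outside $K$. It belongs to $W^{1,2}$, because
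\[
\sum_I\int|D\phi_I|^2=C\sum_k(2\lambda)^k<\infty.
\]
The last component of $u^0$ takes every value in $[0,1]$ on $S_IO$ whenever $|I|\equiv0$. So $u$ is essentially discontinuous at every point of $K$.

Let $\mathcal N(Du)\coloneqq\sum_j\mathcal N_0(Du^j)$. Outside $K$,
\[
\mathcal N(Du)=\sum_I\lambda^{-2|I|}\varrho\circ S_I^{-1}=(\vartheta-1)\sum_{|I|\ge1}\lambda^{-2|I|}\sigma\circ S_I^{-1}-\sigma.
\]
Let $\Omega\subset B_R$ be a ball centered on $K$ and disjoint from $\spt\sigma$. Each $x\in\Omega\setminus K$ lies in some $S_IP$ with $k\coloneqq|I|\ge1$. Therefore
\begin{equation}\label{positive}
\mathcal N(Du(x))\ge c\lambda^{-2k},\qquad c\lambda^{-k}\le|Du(x)|\le C\lambda^{-k}.
\end{equation}

\emph{Step 3: the direction of $Du$.} We claim that $E\coloneqq Du/|Du|$ satisfies
\begin{equation}\label{direction}
|E(x)-E(y)|\le C|u(x)-u(y)|^\alpha\qquad\text{for }x,y\in\Omega\setminus K.
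\end{equation}
We may assume that $|u(x)-u(y)|<1/2$. Let $x\in S_IP$ and $k=|I|$. The last component of the block $u^k$ equals $1$ at $x$, so it is positive at $y$. Hence $y\in\spt\phi_J$ for some $J$ whose length $k'$ is congruent to $k$ modulo $\ell$.

Let $|i|\le\ell_0$. Near $x$, the block $u^{k+i}$ consists of at most one term, and this term has length $k+i$. Near $y$ the same holds with length $k'+i$. Thus there are points $x_i,y_i\in\R^3$, chosen outside $\spt\phi$ if there is no such term, for which
\begin{align*}
u^{k+i}(x)&=\phi(x_i),&\lambda^kDu^{k+i}(x)&=\lambda^{-i}D\phi(x_i),\\
u^{k+i}(y)&=\phi(y_i),&\lambda^{k'}Du^{k+i}(y)&=\lambda^{-i}D\phi(y_i).
\end{align*}
These values of $i$ exhaust all blocks, so \eqref{encode} gives
\[
|\lambda^kDu(x)-\lambda^{k'}Du(y)|\le C|u(x)-u(y)|^\alpha.
\]
Since $\lambda^k|Du(x)|\ge c$, this proves \eqref{direction}.

\emph{Step 4: the integrand.} If $n>3$, extend $u$ independently of the remaining variables, and replace $\Omega$ by $\Omega\times(0,1)^{n-3}$. The form $\mathcal N$ is still a null Lagrangian. The set of discontinuities has dimension $n-3+\log2/\log(1/\lambda)$, which exceeds $d$ if $\lambda$ is close to $1/2$.

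By \eqref{positive}, $\mathcal N(E(x))\ge c_0>0$. Decomposing $z$ along $E(x)$ and its orthogonal complement, we find $\Lambda,c_1>0$ such that every projection $I-E(x)\otimes E(x)$ lies in the compact convex set
\[
\mathcal Q\coloneqq\big\{Q=Q^T:\ 0\le Q\le I,\quad\mathcal N(z)+\Lambda Qz\cdot z\ge c_1|z|^2\text{ for all }z\in\R^{N\times n}\big\}.
\]
By \eqref{direction}, the formula
\[
Q(u(x))\coloneqq I-E(x)\otimes E(x),
\]
for $x$ outside the singular set, defines an $\alpha$-H\"older map on a subset of $\R^N$. Extend it componentwise to an $\alpha$-H\"older map on $\R^N$, and compose with the nearest point projection onto $\mathcal Q$. We obtain $Q\in C^{0,\alpha}(\R^N;\mathcal Q)$ with $Q(u)Du=0$ almost everywhere.

Define the symmetric tensor $A$ by
\[
A(y)z\cdot z\coloneqq\mathcal N(z)+\Lambda Q(y)z\cdot z.
\]
It is bounded, uniformly positive definite and of class $C^{0,\alpha}$. For every $w\in u+W_0^{1,2}(\Omega;\R^N)$,
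\[
\int_\Omega A(w)Dw\cdot Dw\ge\int_\Omega\mathcal N(Dw)=\int_\Omega\mathcal N(Du)=\int_\Omega A(u)Du\cdot Du.
\]
So $u$ is a minimizer. Finally, $A(u)Du=\frac12D\mathcal N(Du)$ is divergence-free, because $\mathcal N$ is a null Lagrangian.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Beck} L. Beck, \emph{Elliptic regularity theory. A first course}, Springer, 2016.

\bibitem{BCS} L. Beck, E. Cinti, C. Seis, \emph{Optimal regularity of isoperimetric sets with H\"older densities}, arXiv:2304.05867.

\bibitem{CP} E. Cinti, A. Pratelli, \emph{The $\eps-\eps^\beta$ property, the boundedness of isoperimetric sets in $\R^N$ with density, and some applications}, J. Reine Angew. Math. 728 (2017).

\bibitem{DKMS} C. De Filippis, J. Kristensen, G. Mingione, A. Strong, \emph{The singular set of minima of multiple integrals}, arXiv:2609.11546.

\bibitem{DKM} F. Duzaar, J. Kristensen, G. Mingione, \emph{The existence of regular boundary points for non-linear elliptic systems}, J. Reine Angew. Math. 602 (2007).

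\bibitem{Fed} H. Federer, \emph{The singular sets of area minimizing rectifiable currents with codimension one and of area minimizing flat chains modulo two with arbitrary codimension}, Bull. Amer. Math. Soc. 76 (1970).

\bibitem{FM} M. Foss, G. Mingione, \emph{Partial continuity for elliptic problems}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 25 (2008).

\bibitem{GG82} M. Giaquinta, E. Giusti, \emph{On the regularity of the minima of variational integrals}, Acta Math. 148 (1982).

\bibitem{GG83} M. Giaquinta, E. Giusti, \emph{Differentiability of minima of non-differentiable functionals}, Invent. Math. 72 (1983).

\bibitem{GG84} M. Giaquinta, E. Giusti, \emph{The singular set of the minima of certain quadratic functionals}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 11 (1984).

\bibitem{Giusti} E. Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, 2003.

\bibitem{GM} E. Giusti, M. Miranda, \emph{Un esempio di soluzioni discontinue per un problema di minimo relativo ad un integrale regolare del calcolo delle variazioni}, Boll. Un. Mat. Ital. (4) 1 (1968).

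\bibitem{JMS} O. John, J. Mal\'y, J. Star\'a, \emph{Nowhere continuous solutions to elliptic systems}, Comment. Math. Univ. Carolin. 30 (1989).

\bibitem{KM05} J. Kristensen, G. Mingione, \emph{The singular set of $\omega$-minima}, Arch. Ration. Mech. Anal. 177 (2005).

\bibitem{KM06} J. Kristensen, G. Mingione, \emph{The singular set of minima of integral functionals}, Arch. Ration. Mech. Anal. 180 (2006).

\bibitem{KM07} J. Kristensen, G. Mingione, \emph{The singular set of Lipschitzian minima of multiple integrals}, Arch. Ration. Mech. Anal. 184 (2007).

\bibitem{KM10} J. Kristensen, G. Mingione, \emph{Boundary regularity in variational problems}, Arch. Ration. Mech. Anal. 198 (2010).

\bibitem{Min03a} G. Mingione, \emph{The singular set of solutions to non-differentiable elliptic systems}, Arch. Ration. Mech. Anal. 166 (2003).

\bibitem{Min03b} G. Mingione, \emph{Bounds for the singular set of solutions to non linear elliptic systems}, Calc. Var. Partial Differential Equations 18 (2003).

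\bibitem{Min06} G. Mingione, \emph{Regularity of minima: an invitation to the dark side of the calculus of variations}, Appl. Math. 51 (2006).

\bibitem{Sch} T. Schmidt, \emph{A simple partial regularity proof for minimizers of variational integrals}, NoDEA Nonlinear Differential Equations Appl. 16 (2009).

\bibitem{Sou} J. Sou\v cek, \emph{Singular solutions to linear elliptic systems}, Comment. Math. Univ. Carolin. 25 (1984).

\bibitem{SY} V. \v Sver\'ak, X. Yan, \emph{A singular minimizer of a smooth strongly convex functional in three dimensions}, Calc. Var. Partial Differential Equations 10 (2000).

\bibitem{Tam} I. Tamanini, \emph{Regularity results for almost minimal oriented hypersurfaces in $\R^n$}, Quaderni del Dipartimento di Matematica dell'Universit\`a di Lecce, 1984.

\end{thebibliography}

\end{document}
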